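\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newfont{\cyr}{wncyr10 scaled\magstep1}
\newcommand{\sha}{\mbox{\cyr\char '130}}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cD}{{\cal D}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\el}{{\mathfrak l}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gn}{{\mathfrak n}}
\newcommand{\rb}{\bar{\rho}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
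\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The distribution of Tate--Shafarevich groups of newforms
and of modular symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Delaunay predicted how often a given finite group occurs as the $p$-part of a
Tate--Shafarevich group. For every prime $p\geq 7$ we prove his law, in
coranks $0$ and $1$, for a family of modular abelian varieties over $\Q$
obtained from one mod $p$ representation by raising the level
(Theorem \ref{MainA}). The same law governs the numbers $\tilde{\delta}_{m}$
which Kurihara built from the modular symbols of an elliptic curve.
He conjectured that at least one of them is a unit. We show that the units
have density $\frac{1}{2}\prod_{i\geq 1}(1-p^{1-2i})$, and we find the density
of each valuation (Theorem \ref{MainB}). Both theorems are unconditional.

\section{Introduction}

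\subsection{Delaunay's law}

In \cite{Ku}, Kurihara attaches numbers $\tilde{\delta}_{m}$ to an elliptic
curve over $\Q$ and to products $m$ of auxiliary primes. For suitable $m$ with
$\tilde{\delta}_{m}$ a unit, he obtains a square relation matrix of the dual
Selmer group from cohomology classes ramified at the primes of $m$.
His conjecture that some $\tilde{\delta}_{m}$ is a unit was shown to be
equivalent to the main conjecture by Sakamoto \cite{Sa} and Kim \cite{Kim},
and is now a theorem (see \cite{BCGS}, \cite{CS}). These results describe one
Selmer group at a time. Our subject is how often each structure occurs.

A {\it symplectic $p$-group} is a finite abelian $p$-group $G$ with a
non-degenerate alternating pairing into $\Q_{p}/\Z_{p}$. It is determined up to
isomorphism by the underlying group. Let $\Sp(G)$ be its automorphism group,
and put
$$\mu_{r}(G)=\frac{(\#G)^{1-r}}{\#\Sp(G)}\prod_{i>r}(1-p^{1-2i}).$$
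Delaunay \cite{De1}, \cite{De2} conjectured that $\sha[p^{\infty}]\simeq G$ for
a proportion $\mu_{r}(G)$ of the elliptic curves of rank $r$. Bhargava, Kane,
Lenstra, Poonen and Rains explained this law by random relation matrices.

\begin{Theorem} {\rm (\cite{BKLPR} Theorem 1.10)} \label{Model}
Let $r\in\{0,1\}$ and $n\equiv r \pmod 2$. The cokernel of a Haar random
alternating $n\times n$ matrix over $\Z_{p}$ is almost surely of the form
$\Z_{p}^{r}\oplus G$ with $G$ symplectic. As $n\to\infty$, the law of $G$ tends
to the probability measure $\mu_{r}$.
\end{Theorem}

For $p=2$, Smith \cite{Sm} proved the law in families of quadratic twists,
after work of Heath-Brown, Swinnerton-Dyer and Kane on $2$-Selmer groups.
For odd $p$, Bhargava and Shankar found the average orders of the $3$- and
$5$-Selmer groups. Klagsbrun, Mazur and Rubin \cite{KMR} found the distribution
of the first Selmer rank of twists by characters of order $p$, in a special
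ordering. Smith \cite{Sm} also treats the higher ranks of such twists, but these
twists are not self-dual over their coefficient field. As far as we know,
Delaunay's law for the whole $p$-primary group has not been established for
odd $p$ in any family over a number field.

\subsection{Main Results} \label{subsec12}

For a set $\cP$ of primes, let $\cN$ be the set of squarefree products of its
elements, including $1$. For ${\cal A}\subset{\cal B}\subset\cN$, the
{\it density} of ${\cal A}$ in ${\cal B}$ is the Dirichlet density
$$\lim_{s\to 1^{+}}\ \sum_{m\in{\cal A}}m^{-s}\Big/\sum_{m\in{\cal B}}m^{-s}.$$
The lower density is defined with $\liminf$.

Let $p\geq 7$, and let $\rb:G_{\Q}\longrightarrow\GL_{2}(\F_{p})$ be a
representation such that \\
(a) $\rb$ is surjective and $\det\rb$ is the cyclotomic character, \\
(b) $\rb$ is finite flat at $p$, \\
(c) the prime-to-$p$ conductor $N$ of $\rb$ is squarefree. \\
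By Mazur's theorem, $E[p]$ is an example for every semistable $E/\Q$ and every
good prime $p\geq 11$. We put
\begin{equation} \label{DefP}
\cP=\{\ell\nmid Np \ \mid\ \ell\not\equiv\pm 1 \ ({\rm mod}\ p),\ \
\tr\rb(\Frob_{\ell})=\ell+1\}.
\end{equation}
For each $m\in\cN$ there is a newform of weight $2$ on $\Gamma_{0}(Nm)$, with
coefficients in $\overline{\Q}_{p}$, whose residual representation is $\rb$
(Khare and Wintenberger \cite{KW}, Diamond and Taylor \cite{DT}).
We call $m$ {\it rigid} if $\rb$ has no nontrivial first order deformation of
level $m$ (see \S\ref{subsec21}). In that case the newform is unique and its
coefficients lie in $\Z_{p}$. Let $B_{m}/\Q$ be an abelian variety attached to
it on which the maximal order of the Hecke field acts, and let $\gp$ be the
prime of that order given by the embedding into $\Z_{p}$. We write
$${\cal S}_{m}=\Sel(B_{m}/\Q,B_{m}[\gp^{\infty}]).$$
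For $r\in\{0,1\}$, let $\cN_{r}$ be the set of rigid $m$ for which the corank of
${\cal S}_{m}$ is congruent to $r$ modulo $2$.

\begin{Theorem} \label{MainA}
Let $r\in\{0,1\}$. \\
{\rm (1)} The lower density of $\cN_{r}$ in $\cN$ is at least
$\frac{1}{2}(1-\frac{1}{p-1})$. \\
{\rm (2)} For every symplectic $p$-group $G$, the set of $m\in\cN_{r}$ with
$${\cal S}_{m}\simeq(\Q_{p}/\Z_{p})^{r}\oplus G$$
has density $\mu_{r}(G)$ in $\cN_{r}$.
\end{Theorem}

For $r=0$ the group $G$ is $\sha(B_{m}/\Q)[\gp^{\infty}]$. For $r=1$ it is the
quotient of that group by its divisible part. In particular, every symplectic
$p$-group is the $\gp$-part of $\sha(B_{m}/\Q)$ for a positive proportion of
the levels.

\vspace{5mm}

We turn to modular symbols. Let $E/\Q$ be an elliptic curve with newform $f$
and N\'{e}ron period $\Omega_{E}^{+}$. Let $p\geq 5$ be a good ordinary prime
such that $G_{\Q}\longrightarrow\GL(T_{p}E)$ is surjective and
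$p\nmid\Tam(E)\cdot\#E(\F_{p})$. Fix $k\geq 1$. Following \cite{Ku}, we take
\begin{equation} \label{DefPK}
\cP=\{\ell \mbox{ good for } E \ \mid\ \ell\equiv 1\ ({\rm mod}\ p^{k}),\ \
E(\F_{\ell})[p^{k}]\simeq\Z/p^{k}\}.
\end{equation}
Choose surjective homomorphisms
$\log_{\ell}:\F_{\ell}^{\times}\longrightarrow\Z/p^{k}$, and put, for
$m\in\cN$,
$$\tilde{\delta}_{m}=\sum_{a\in(\Z/m)^{\times}}
\frac{{\rm Re}\,(2\pi i\int_{\infty}^{a/m}f(z)dz)}{\Omega_{E}^{+}}
\prod_{\ell\mid m}\log_{\ell}(a)\ \in\Z/p^{k}.$$

\begin{Theorem} \label{MainB}
For $0\leq 2j<k$, the set of $m$ with $\ord_{p}(\tilde{\delta}_{m})=2j$ has
density
$$\frac{1}{2}\,p^{-j}\prod_{i=1}^{j}(1-p^{-2i})^{-1}
\prod_{i\geq 1}(1-p^{1-2i})$$
in $\cN$. Outside these sets and a set of density zero,
$\tilde{\delta}_{m}=0$.
\end{Theorem}

The case $j=0$ is a quantitative form of Conjecture 1.2.1 of \cite{Ku}.

The difficulty in Theorem \ref{MainA} is that the Galois module
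$B_{m}[\gp^{k}]$ varies with $m$ in a way which we cannot describe.
However, it stays a deformation of the required kind when $m$ is multiplied by
a prime at which it is unramified and has Frobenius eigenvalue $1$.
Such primes were used by Khare \cite{Kh} and by Bertolini and Darmon \cite{BD}
for a fixed representation. We count pairs consisting of a level and a
deformation modulo $p^{k}$, and we show that multiplication by random primes of
this kind preserves the distribution of the pairs (\S\ref{subsec41}).
The new primes produce an alternating relation matrix, made of classes with one
singular prime as in \cite{Ku}. We prove that this matrix is uniformly
distributed, independently of the rigidity of the level (\S\ref{subsec42}).
This needs the Chebotarev theorem for primes much smaller than $m$ in fields
ramified at $m$, which we prove for almost all $m$ in \S\ref{section3}.

\section{Selmer groups and relation matrices} \label{section2}

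We treat the two settings together. In {\it Case {\rm (L)}} we are given $\rb$
and the set (\ref{DefP}). In {\it Case {\rm (K)}} we are given $E$ and the set
(\ref{DefPK}), and $\rb=E[p]$. Let $S$ consist of $p$ and the primes dividing
$N$ in Case (L), and of $p$ and the bad primes in Case (K).
We fix $k\geq 1$ and put $q=p^{k}$, $A=\Z/q$ and $K_{0}=\Q(\rb)$.
The number of prime factors of $m$ is denoted by $\epsilon(m)$.

\subsection{Deformations} \label{subsec21}

Consider Case (L). A deformation of $\rb$ has {\it level $m$} if its determinant
is cyclotomic, it is flat at $p$, it is unramified outside $Nmp$, and at each
$\ell\mid Nm$ it is an extension of $\chi_{\ell}$ by $\chi_{\ell}(1)$.
Here $\chi_{\ell}=1$ for $\ell\mid m$. For $\ell\mid N$, $\chi_{\ell}$ is the
unramified character of order at most $2$ determined by $\rb$, and the condition
is that of minimal ramification.

We recall the standard facts on this problem (\cite{DDT} Chapter 2, \cite{Ra},
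\cite{Ta} \S 1). Put $\g={\rm ad}^{0}\rb$. For $\ell\in\cP$ we have
$\g=\F_{p}\oplus\F_{p}(1)\oplus\F_{p}(-1)$ over $\Q_{\ell}$, so
$H^{1}(\Q_{\ell},\g)$ is the direct sum of the two lines
$$H^{1}_{ur}=H^{1}(\Q_{\ell},\F_{p}),\qquad
H^{1}_{tr}=H^{1}(\Q_{\ell},\F_{p}(1)).$$
Their annihilators in $H^{1}(\Q_{\ell},\g(1))$ are the unramified line and a
complementary line. The deformations of level $m$ are represented by a ring
$R_{m}$. Its tangent space $\Sel(m,\g)\subset H^{1}(\Q,\g)$ is defined by fixed
conditions at $S$, by $H^{1}_{tr}$ at $\ell\mid m$, and by the unramified
condition elsewhere. The dual Selmer group $\Sel(m,\g(1))$ has the same
dimension, which we denote by $e(m)$. The level $m$ is rigid when $e(m)=0$.

Let $\cD(m)$ be the set of deformations of level $m$ to $A$. Since $R_{m}$ is a
quotient of a power series ring in $e(m)$ variables over $\Z_{p}$,
\begin{equation} \label{Count}
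\#\cD(m)\leq q^{e(m)}.
\end{equation}
Every newform of weight $2$ on $\Gamma_{0}(Nm)$ lifting $\rb$ gives a point of
$R_{m}$ in characteristic zero. Hence $R_{m}=\Z_{p}$ for rigid $m$. This proves
the uniqueness stated in \S\ref{subsec12}, and shows that
$\cD(m)=\{B_{m}[\gp^{k}]\}$ for such $m$.

In Case (K) we put $\cD(m)=\{E[q]\}$ and $e(m)=0$ for all $m$.

\subsection{Selmer groups} \label{subsec22}

Let $\rho\in\cD(m)$, with underlying module $M$. The determinant gives an
alternating pairing $M\times M\longrightarrow A(1)$, so the local Tate pairing
$\langle\ ,\ \rangle$ on $H^{1}(\Q_{\ell},M)$ is symmetric. We define
$\Sel(m,\rho)\subset H^{1}(\Q,M)$ by the unramified condition outside $S$ and
$m$, together with the following conditions.

In Case (L), at $p$ we take the flat cohomology over $\Z_{p}$ of the unique
finite flat model of $M$. At $\ell\mid Nm$ we take the kernel of
$H^{1}(\Q_{\ell},M)\longrightarrow H^{1}(\Q_{\ell},A(\chi_{\ell}))$.

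In Case (K), at $\ell\in S$ we take the Kummer image. At $\ell\mid m$ we take
the classes which split over $\Q_{\ell}(\mu_{\ell})$.

The same definitions modulo $p$ give $\Sel(m,\rb)$. We put
$d(m)=\dim_{\F_{p}}\Sel(m,\rb)$.

\begin{Lemma} \label{Local}
Each local condition is its own annihilator, and
$\Sel(m,\rho)[p]=\Sel(m,\rb)$. In Case {\rm (L)}, if $m$ is rigid, then
$\Sel(m,\rho)={\cal S}_{m}[q]$.
\end{Lemma}

\noindent Proof.
Since $H^{0}(\Q,\rb)=0$, we have $H^{1}(\Q,M)[p]=H^{1}(\Q,M[p])$. So for the
second assertion it suffices that each condition for $M[p]$ is the inverse image
of the condition for $M$. Both properties are standard for the unramified and
Kummer conditions. For the condition at $\ell\mid m$ in Case (K), see
\cite{MR} Proposition 1.3.2 and Lemma 3.7.4.

The flat condition is self-dual by \cite{Mi} III, Corollary 1.4. For a finite
flat group scheme, passing from $\Z_{p}$ to $\Q_{p}$ is bijective on $H^{0}$ and
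injective on $H^{1}$. A diagram chase with
$0\to M[p]\to M\to M/M[p]\to 0$ then gives the inverse image property.
At $\ell\mid Nm$, self-duality holds because the submodule $A(\chi_{\ell})(1)$
is its own orthogonal complement in $M$. The inverse image property holds
because $H^{1}(\Q_{\ell},\F_{p}(\chi_{\ell}))$ injects into
$H^{1}(\Q_{\ell},A(\chi_{\ell}))$.

Finally, $B_{m}$ has good reduction at $p$ and purely toric reduction at
$\ell\mid Nm$. Its Kummer image is the flat condition at $p$, and by rigid
analytic uniformization it is our condition at $\ell\mid Nm$.
This gives the last assertion.

\vspace{5mm}

We call $\ell\in\cP$ {\it special} for $\rho$ if $\rho$ is unramified at $\ell$
and $M/(\Frob_{\ell}-1)M\simeq A$. Let $\cP_{\rho}$ be the set of special
primes. In Case (K) it is all of $\cP$. For $\ell\in\cP$ not dividing $m$, the
definitions give
\begin{equation} \label{Switch}
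\rho\in\cD(m\ell)\ \mbox{and}\ \ell\in\cP_{\rho}
\quad\Longleftrightarrow\quad
\rho\in\cD(m)\ \mbox{and}\ \ell\in\cP_{\rho}.
\end{equation}

The set $\cP_{\rho}$ is defined by a condition $\rho(\Frob_{\ell})\in C_{\rho}$,
where $C_{\rho}$ is a conjugation invariant subset of the image of $\rho$ whose
elements are triangularizable modulo $p$. It is not empty. In Case (L), for
instance, it contains an element of order prime to $p$ lifting
${\rm diag}(1,2)$.

For special $\ell$ we have $H^{1}(\Q_{\ell},M)=H^{1}_{ur}\oplus H^{1}_{tr}$,
where $H^{1}_{tr}$ is the condition imposed when $\ell$ divides the level.
Both summands are free of rank one over $A$. In Case (L) this follows from
$M=A\oplus A(1)$, and in Case (K) from \cite{MR} Lemma 1.2.4.

\subsection{Adding one prime} \label{subsec23}

A {\it pointed prime} $\el$ is a prime $\ell$ together with a place of
$\overline{\Q}$ above it. It has a Frobenius element $\phi_{\el}$, defined
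modulo inertia. We always write $\ell$, $\ell_{i}$ for the primes under
$\el$, $\el_{i}$.

For each $\sigma\in C_{\rho}$ fix an isomorphism $M/(\sigma-1)M\simeq A$.
If $\ell\in\cP_{\rho}$ and $c\in H^{1}(\Q_{\ell},M)$ is unramified, its
{\it value} $c(\el)\in A$ is the image of $c(\phi_{\el})$. This identifies
$H^{1}_{ur}$ with $A$. In the same way we define values in $\F_{p}$, at all
$\ell\in\cP$, for $\rb$ and, in Case (L), for $\g$ and $\g(1)$.

\begin{Lemma} \label{OnePrime}
Let $\ell\in\cP$, $\ell\nmid m$. Let $(W,W^{*})$ be $(\rb,\rb)$ or, in Case
{\rm (L)}, $(\g,\g(1))$. \\
{\rm (1)} The dimensions of $\Sel(m,W)$ and $\Sel(m\ell,W)$ differ by at most
one. \\
{\rm (2)} If the value at $\el$ is nonzero on both $\Sel(m,W)$ and
$\Sel(m,W^{*})$, then $\Sel(m\ell,W)$ is its kernel on $\Sel(m,W)$. \\
{\rm (3)} $d(m\ell)=d(m)\pm 1$.
\end{Lemma}

\noindent Proof.
Both groups in (1) contain, with codimension at most one, the group with the
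zero condition at $\ell$. Let $H$ be the group with no condition at $\ell$.
In (2), the reciprocity law applied to a class of $\Sel(m,W^{*})$ with nonzero
value shows that $H=\Sel(m,W)$, and the assertion follows.
For (3), Poitou--Tate duality shows that the image of $H$ in
$H^{1}(\Q_{\ell},\rb)$ is an isotropic line. Since $p$ is odd, the only such
lines are $H^{1}_{ur}$ and $H^{1}_{tr}$.

\begin{Lemma} \label{Onto}
Let $W=\rb$ and $K=\Q(\rho)$; or, in Case {\rm (L)}, let $W=\g$ or $\g(1)$ and
$K=K_{0}$. For every finite subspace $V\subset H^{1}(\Q,W)$, the evaluation map
$G_{K}\longrightarrow\Hom(V,W)$ is surjective.
\end{Lemma}

\noindent Proof.
As $W$ is absolutely irreducible, it is enough that $H^{1}(\Gal(K/\Q),W)=0$.
In the first case the image of $\rho$ contains $-1$, which is the only element
of order $2$ lifting $-1$. In the second case we use
$H^{1}(\SL_{2}(\F_{p}),\g)=0$ for $p\geq 7$ (\cite{DDT} Lemma 2.48).

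\vspace{5mm}

By Lemma \ref{Onto} and the Chebotarev theorem, a nonzero class has value zero
at a proportion $1/p$ of $\cP$. So repeated use of Lemma \ref{OnePrime} (2)
gives a rigid level $m_{*}$, as in \cite{Ra}. We fix one, taking $m_{*}=1$ in
Case (K). Let $S^{+}$ be the union of $S$ and the set of primes dividing
$m_{*}$.

\subsection{Relation matrices} \label{subsec24}

\begin{Proposition} \label{Alt}
Let $\rho\in\cD(m)$ and suppose $d(m)=0$. For each pointed prime $\el$ with
$\ell\in\cP_{\rho}$ and $\ell\nmid m$, there is a class
$c_{\el}\in H^{1}(\Q,M)$, unramified outside $S$ and $m\ell$, whose localization
at $\ell$ generates $H^{1}_{tr}$, with the following property.
For distinct such primes $\ell_{1},\ldots,\ell_{n}$, the matrix given by
$$a_{ij}=c_{\el_{i}}(\el_{j})\quad(i\neq j),\qquad a_{ii}=0$$
is alternating, and its kernel is isomorphic to
$\Sel(m\ell_{1}\cdots\ell_{n},\rho)$.
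\end{Proposition}

\noindent Proof.
Let $t_{\el}$ be the generator of $H^{1}_{tr}$ with
$\langle x,t_{\el}\rangle=x(\el)$ for $x\in H^{1}_{ur}$.
We have $\Sel(m,\rho)=0$ by Lemma \ref{Local}. By Poitou--Tate duality, the
group obtained by dropping the conditions at $\ell_{1},\ldots,\ell_{n}$ maps
isomorphically to $\bigoplus_{i}H^{1}(\Q_{\ell_{i}},M)/H^{1}_{ur}$.
Let $c_{\el}$ be the unique class which satisfies the conditions of level $m$
away from $\ell$ and is of the form $t_{\el}+x$ at $\ell$, with
$x\in H^{1}_{ur}$.

The reciprocity law for $c_{\el}\cup c_{\el}$ gives $2x(\el)=0$, so $x=0$.
For $c_{\el_{i}}\cup c_{\el_{j}}$ it gives $a_{ij}+a_{ji}=0$.
The class $\sum_{i}x_{i}c_{\el_{i}}$ lies in $H^{1}_{tr}$ at $\ell_{j}$ exactly
when $\sum_{i}x_{i}a_{ij}=0$. This proves the proposition.

\vspace{5mm}

There is a similar matrix for $\g$. We have no control over its diagonal, and
will use only that each diagonal entry depends on a single prime.

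\begin{Proposition} \label{Adj}
In Case {\rm (L)}, let $m\in\cN$ and $e=e(m)$. There are \\
$\bullet$ linearly independent $u_{1},\ldots,u_{e}\in H^{1}(\Q,\g)$ and linearly
independent $v_{1},\ldots,v_{e}\in H^{1}(\Q,\g(1))$, unramified outside $S^{+}$
and $m$, and \\
$\bullet$ for each pointed prime $\el$ with $\ell\in\cP$ and
$\ell\nmid mm_{*}$, an element $b(\el)\in\F_{p}$ and classes
$h_{\el}\in H^{1}(\Q,\g)$, $h_{\el}^{*}\in H^{1}(\Q,\g(1))$, ramified at $\ell$
and unramified outside $S^{+}$ and $m\ell$, \\
with the following property. For distinct such primes
$\ell_{1},\ldots,\ell_{n}$, the number $e(m\ell_{1}\cdots\ell_{n})$ is the
corank of the square matrix
\begin{equation} \label{AdjMatrix}
\left(\begin{array}{cc}
0 & (u_{\alpha}(\el_{j}))_{\alpha,j}\\
(v_{\beta}(\el_{i}))_{i,\beta} & (b_{ij})_{i,j}
\end{array}\right)
\end{equation}
of size $e+n$, where $b_{ii}=b(\el_{i})$ and
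$b_{ij}=h_{\el_{i}}(\el_{j})=h^{*}_{\el_{j}}(\el_{i})$ for $i\neq j$.
\end{Proposition}

\noindent Proof.
For $x\in\cP$, let $L_{x}^{0}\subset H^{1}(\Q_{x},\g)$ be the condition of level
$m_{*}$, and $L_{x}^{1}$ the other one of the two lines. Choose generators
$t_{x}$ of $L_{x}^{1}$ and $t_{x}^{*}$ of its annihilator. For a pointed prime
not dividing $mm_{*}$, choose them so that pairing with them gives the value of
an unramified class.

Since $e(m_{*})=0$, there is a unique $f_{x}\in H^{1}(\Q,\g)$ which satisfies the
conditions of level $m_{*}$ away from $x$ and is congruent to $t_{x}$ modulo
$L_{x}^{0}$. Likewise there is a unique $f_{x}^{*}\in H^{1}(\Q,\g(1))$ which
satisfies the dual conditions away from $x$ and is congruent to $-t_{x}^{*}$
modulo the annihilator of $L_{x}^{0}$. Put
$w(x,z)=\langle f_{x},t_{z}^{*}\rangle$, the pairing being taken at $z$.
For $x\neq z$, reciprocity gives $w(x,z)=\langle t_{x},f_{z}^{*}\rangle$.
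As in the previous proof, for any $m'\in\cN$ the space $\Sel(m',\g)$ is the left
kernel of $(w(x,z))$, where $x$, $z$ run over the primes dividing exactly one of
$m'$ and $m_{*}$.

For $m'=m$ this matrix has corank $e$. Fix an invertible submatrix of maximal
size, with row set $I_{1}$ and column set $I_{2}$. In the matrix for
$m'=m\ell_{1}\cdots\ell_{n}$, pass to the Schur complement
$$w'(x,z)=w(x,z)-w(x,I_{2})\,w(I_{1},I_{2})^{-1}\,w(I_{1},z).$$
This does not change the corank, and the $e\times e$ block of the remaining old
rows and columns is zero.

For fixed $x$ and a new prime $z\neq x$, the entry $w'(x,z)$ is the value at $z$
of $f_{x}$ minus a combination of the $f_{y}$ ($y\in I_{1}$) whose coefficients
depend only on $x$. This class is a $u_{\alpha}$ when $x$ is old, and $h_{x}$
when $x$ is new. The columns give $v_{\beta}$ and $h_{z}^{*}$ in the same way
from the $f_{z}^{*}$. Linear independence is inherited from the $f_{x}$ and the
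$f_{z}^{*}$. Putting $b(\el)=w'(\el,\el)$ completes the proof.

\section{The Chebotarev theorem for almost all levels} \label{section3}

From now on $s\to 1^{+}$. We put $X=\exp(1/(s-1))$ and $\Lambda=\log\log X$, so
that $\sum_{\ell}\ell^{-s}=\Lambda+O(1)$. Let $\PP$ be the probability measure
on $\cN$ proportional to $m^{-s}$. The events $\ell\mid m$ are independent
under $\PP$, with probabilities $\ell^{-s}/(1+\ell^{-s})$.
Let $\pi$ be the law of the random pointed prime obtained by choosing $\ell$
among all primes with weight $\ell^{-s}$, and then a Haar random place above it.

Fix an integer $t$ with $12q^{2}\leq p^{t}$, and put $D=q^{6}p^{3t+6}$.
A {\it $D$-field} is a Galois extension of $\Q$ of degree at most $D$ which is a
$p$-extension of $K_{0}$. Implied constants, and the positive constants $c$ and
$C$, may depend on the fixed data, including $k$ and $m_{*}$.

\subsection{A large sieve inequality}

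The argument here is Linnik's method of bounding the number of exceptional
characters. For much more general results of this type, see \cite{PTW} and
\cite{LS}.

Let $F\subset K_{0}$ be the field fixed by the upper triangular matrices.
For a $D$-field $L$, the group $\Gal(L/F)$ has a normal Sylow $p$-subgroup with
quotient $(\F_{p}^{\times})^{2}$. So it is supersolvable, and the $L$-function
of each nontrivial irreducible character is the entire $L$-function of a Hecke
character.

Let $\Psi$ be the set of nontrivial irreducible complex characters of $G_{F}$
which factor through a $D$-field. For $\psi\in\Psi$, let $r_{\psi}$ be the
product of the rational primes outside $S^{+}$ above which $\psi$ ramifies.
Then $\psi$ factors through a $D$-field of discriminant $O(r_{\psi}^{D})$.
For a prime $\gp$ of $F$, let $\psi(\gp)$ be the trace of Frobenius on the
inertia invariants, and put
$$T_{\psi}(y)=\sum_{y<N\gp\leq 2y}\psi(\gp)N\gp^{-s}.$$
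We let $y$ run over the powers of $2$ with $\exp(\Lambda^{10})\leq y\leq X$, and
call $\psi$ {\it $y$-exceptional} if $|T_{\psi}(y)|>(\log y)^{-2}$.

\begin{Lemma} \label{Sieve}
Suppose that $s$ is close to $1$. If $\psi$ is $y$-exceptional, then
$r_{\psi}\geq\exp(c\Lambda^{5})$. For $Q\leq 2\exp((\log X)^{2})$, at most
$Q^{1/2}$ characters with $r_{\psi}\leq Q$ are $y$-exceptional.
\end{Lemma}

\noindent Proof.
An exceptional zero of the zeta function of a $D$-field comes from a quadratic
subfield (Stark \cite{St} Theorem 3). Such a subfield lies in $K_{0}$, so the
zero stays away from $1$. The effective Chebotarev theorem (\cite{LO}
Theorem 1.3) and partial summation therefore give
$T_{\psi}(y)\ll\exp(-c\sqrt{\log y})$ when $\log r_{\psi}\leq c\sqrt{\log y}$.
This proves the first assertion.

For the second we may assume $Q\geq\exp(c\Lambda^{5})$. Suppose that
$\psi_{1},\ldots,\psi_{R}$ are distinct and $y$-exceptional, with
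$r_{\psi_{i}}\leq Q$ and $R=\lceil Q^{1/2}\rceil$. Let $\psi_{i}^{\flat}$ be the
completely multiplicative function on the ideals of $F$ which equals
$\psi_{i}(\gp)$ at primes with $N\gp^{3/4}>2D^{2}$ and is zero at the other
primes. Comparing Euler factors, we find
$$\sum_{\gn}\psi_{i}^{\flat}(\gn)\overline{\psi_{j}^{\flat}(\gn)}N\gn^{-z}
=L(z,\psi_{i}\overline{\psi_{j}})\,G_{ij}(z),$$
where $G_{ij}$ is holomorphic and bounded by $Q^{O(1)}$ for
${\rm Re}\,z\geq 3/4$. For $i\neq j$ the $L$-function is a product of boundedly
many entire Hecke $L$-functions of conductor $Q^{O(1)}$. Moving the contour to
${\rm Re}\,z=3/4$ and using the convexity bound, we get
$$\sum_{\gn}\psi_{i}^{\flat}(\gn)\overline{\psi_{j}^{\flat}(\gn)}e^{-N\gn/x}
\ll Q^{C}x^{3/4}\qquad(i\neq j).$$
For $i=j$ the sum is $O(x(\log x)^{C})$, by Rankin's method with
$z=1+1/\log x$. The Hal\'{a}sz--Montgomery inequality now gives, for any complex
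numbers $\gamma_{\gn}$,
$$\sum_{i=1}^{R}\Big|\sum_{N\gn\leq x}\gamma_{\gn}\psi_{i}^{\flat}(\gn)\Big|^{2}
\ll\big(x(\log x)^{C}+RQ^{C}x^{3/4}\big)\sum_{\gn}|\gamma_{\gn}|^{2}.$$

Let $h$ be the least integer with $y^{h}\geq Q^{4C+4}$, and put $x=(2y)^{h}$.
Choose $\gamma_{\gn}$ so that the inner sum is $T_{\psi_{i}}(y)^{h}$. Then
$\sum|\gamma_{\gn}|^{2}\leq h!\,(O(1)/y)^{h}$ and $RQ^{C}x^{3/4}\leq x$. Hence
$$R\,(\log y)^{-4h}\ll(\log x)^{C}\,h!\,O(1)^{h}.$$
Since $\log h$, $\log\log y$ and $\log\log x$ are all $O(\Lambda)$, we obtain
$$\log R\ll h\Lambda\ll\Lambda+\Lambda^{-9}\log Q.$$
This contradicts $\log R\geq\frac{1}{2}\log Q\gg\Lambda^{5}$.

\subsection{Good levels}

We call $m\in\cN$ {\it good} if $m\leq\exp((\log X)^{2})$ and $m$ is not
divisible by $r_{\psi}$ for any $\psi$ which is $y$-exceptional for some $y$.
This notion depends on $s$. Every divisor of a good level is good.

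\begin{Proposition} \label{Good}
{\rm (1)} $\PP(m\mbox{ is not good})=o(1)$. \\
{\rm (2)} Let $m$ be good, and let $L$ be a $D$-field unramified outside $S^{+}$
and $m$. If $\sigma\in\Gal(L/\Q)$ and $\rb(\sigma)$ is triangularizable over
$\F_{p}$, then
$$\pi(\phi_{\el}=\sigma\mbox{ on }L)=[L:\Q]^{-1}+o(1),$$
uniformly in $m$ and $L$. Also $\pi(\ell\mid m)=o(1)$.
\end{Proposition}

\noindent Proof.
(1) The mean of $\log m$ is $O(\log X)$, so the size condition fails with
probability $o(1)$. We have $\PP(r_{\psi}\mid m)\leq 1/r_{\psi}$. Summing this
over dyadic ranges of $r_{\psi}$ by Lemma \ref{Sieve}, and then over the
$O(\log X)$ values of $y$, gives $O(\exp(\Lambda-c\Lambda^{5}/2))$.

\noindent (2) The size condition gives $\sum_{\ell\mid m}1/\ell\ll\log\Lambda$.
This proves the last assertion and allows us to ignore the ramified primes.
After a conjugation we may assume $\sigma\in\Gal(L/F)$. By orthogonality,
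$$\pi(\phi_{\el}=\sigma\mbox{ on }L)=\frac{1}{[L:\Q]\,\Lambda}
\sum_{\psi}\overline{\psi(\sigma)}\sum_{\gp}\psi(\gp)N\gp^{-s}+o(1),$$
where $\psi$ runs over the irreducible characters of $\Gal(L/F)$.
The inner sum is $\Lambda+O(1)$ for $\psi=1$. For $\psi\neq 1$, the primes of
norm at most $2\exp(\Lambda^{10})$ contribute $O(\log\Lambda)$, and those of
norm greater than $X$ contribute $O(1)$. The remaining primes contribute
$O(\sum_{y}(\log y)^{-2})=O(1)$, because $r_{\psi}\mid m$.
This completes the proof.

\vspace{5mm}

For good $m$ and $\rho\in\cD(m)$, let $\pi_{\rho}$ be $\pi$ conditioned on
$\ell\in\cP_{\rho}$, and put $\Lambda_{\rho}=\sum_{\ell\in\cP_{\rho}}\ell^{-s}$.
Applying (2) to $\Q(\rho)$, we have
\begin{equation} \label{Compare}
\Lambda_{\rho}\gg\Lambda,\qquad\pi_{\rho}\leq C\pi.
\end{equation}
Let $L\supset\Q(\rho)$ be as in (2). Under $\pi_{\rho}$, the element
$\phi_{\el}$ is uniformly distributed, up to $o(1)$, on the inverse image of
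$C_{\rho}$ in $\Gal(L/\Q)$. This set is a union of cosets of
$\Gal(L/\Q(\rho))$.

\subsection{Bounds for the residual Selmer groups}

We add primes one at a time, as in the Markov model of \cite{KMR}.

\begin{Proposition} \label{Moment}
$\displaystyle\sum_{m\ {\rm good}}\PP(m)\,(q^{2d(m)}+q^{2e(m)})=O(1)$.
\end{Proposition}

\noindent Proof.
We treat $e$. The proof for $d$ is the same.
Put $w_{\ell}=\log(1+\ell^{-s})$. Choose $\ell_{1},\ell_{2},\ldots$ independently
in $\cP$ with weights $w_{\ell}$, and let $m_{j}$ be the least common multiple
of the first $j$ of them. If $j$ is an independent Poisson variable of mean
$\sum_{\cP}w_{\ell}$, then $m_{j}$ has law $\PP$. So it suffices to bound
$\EE V_{j}$ uniformly in $j$, where $V_{j}=q^{2e(m_{j})}$ if $m_{j}$ is good and
$V_{j}=0$ otherwise. Since $w_{\ell}=\ell^{-s}+O(\ell^{-2})$,
Proposition \ref{Good} (2) applies to these weights.

Fix $m_{j}$. If it is not good, then $V_{j+1}=0$. If $e(m_{j})<t$, then
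$V_{j+1}\leq q^{2t}$. Otherwise choose subspaces of dimension $t$ in
$\Sel(m_{j},\g)$ and in $\Sel(m_{j},\g(1))$. Each of them cuts out a $D$-field.
By Lemma \ref{Onto} and Proposition \ref{Good} (2), each has all its values zero
at $\ell_{j+1}$ with probability $p^{-t}+o(1)$. By Lemma \ref{OnePrime}, $e$
drops by one with probability at least $1-3p^{-t}$, and it never rises by more
than one. In all cases, therefore,
$$\EE(V_{j+1}\mid m_{j})\leq(q^{-2}+3p^{-t}q^{2})V_{j}+q^{2t}
\leq\tfrac{1}{2}V_{j}+q^{2t}.$$
It follows that $\EE V_{j}\leq q^{2e(1)}+2q^{2t}$ for all $j$.

\section{Distribution of the relation matrices} \label{section4}

\subsection{Invariance under special primes} \label{subsec41}

Let $\nu$ be the measure on pairs $(m,\rho)$, $\rho\in\cD(m)$, which gives mass
$\PP(m)$ to each pair with $m$ good, and mass zero to the others.
By (\ref{Count}), Proposition \ref{Moment} and the Cauchy--Schwarz inequality,
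every function $\eta:\cN\longrightarrow[0,1]$ satisfies
\begin{equation} \label{CS}
\int\eta(m)\,d\nu\ll\Big(\sum_{m\ {\rm good}}\PP(m)\eta(m)\Big)^{1/2}.
\end{equation}
In particular, the total mass $|\nu|$ is bounded, and
\begin{equation} \label{Tight}
\nu(d(m)>d_{0}\mbox{ or }e(m)>d_{0})\ll q^{-d_{0}}.
\end{equation}

Fix $n\geq 1$. Given $(m,\rho)$, we choose $\el_{1},\ldots,\el_{n}$
independently with law $\pi_{\rho}$. We write $\EE$ for the expectation over
them, and put $m^{(n)}={\rm lcm}(m,\ell_{1},\ldots,\ell_{n})$.
With probability $1-o(1)$ the $\ell_{i}$ are distinct and prime to $mm_{*}$.
We absorb the opposite event in the error terms without further mention.

\begin{Proposition} \label{Invariance}
{\rm (1)} $\int{\rm Prob}(m^{(n)}\mbox{ is not good})\,d\nu=o(1)$. \\
{\rm (2)} Uniformly for all functions $\Phi$ on pairs with $|\Phi|\leq 1$,
$$\int\Phi(m,\rho)\,d\nu=\int\EE\,\Phi(m^{(n)},\rho)\,d\nu+o(1).$$
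\end{Proposition}

\noindent Proof.
(1) By (\ref{Compare}) and (\ref{CS}), we may replace $\nu$ by $\PP$, and
$\pi_{\rho}$ by the restriction of $\pi$ to $\cP$. A given $m'\in\cN$ then
arises as $m\ell_{1}\cdots\ell_{n}$ with weight
$O(\PP(m')(\epsilon(m')/\Lambda)^{n})$. The moments of $\epsilon(m')/\Lambda$
under $\PP$ are bounded, so the claim follows from Proposition \ref{Good} (1)
and the Cauchy--Schwarz inequality.

\noindent (2) By iteration it suffices to take $n=1$. We use a variance
computation of Tur\'{a}n's type. Let $\omega=\omega(m,\rho)$ be the number of
prime factors of $m$ in $\cP_{\rho}$. For $\ell\nmid m$ we have
$\PP(m\ell)=\ell^{-s}\PP(m)$. Together with (\ref{Switch}) and the fact that
divisors of good levels are good, this gives the exact identity
\begin{equation} \label{Identity}
\int\frac{\omega}{\Lambda_{\rho}}\,\Phi\,d\nu
=\int\EE\big({\bf 1}_{\ell_{1}\nmid m,\ m\ell_{1}\ {\rm good}}\
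\Phi(m\ell_{1},\rho)\big)\,d\nu.
\end{equation}
By (1), the indicator can be removed at a cost of $o(1)$. Taking $\Phi=1$, we
get $\int\omega/\Lambda_{\rho}\,d\nu=|\nu|+o(1)$. The same identity with two
primes gives $\int\omega(\omega-1)/\Lambda_{\rho}^{2}\,d\nu\leq|\nu|$.
As $\Lambda_{\rho}\to\infty$ uniformly, we conclude that
$$\int(\omega/\Lambda_{\rho}-1)^{2}\,d\nu=o(1).$$
Hence the left side of (\ref{Identity}) is $\int\Phi\,d\nu+o(1)$, as required.

\subsection{Independence of the entries} \label{subsec42}

Let $m$ be good and $\rho\in\cD(m)$. We denote by $\eta(m,\rho)$ the probability
that $m^{(2)}$ is not good. Let $Z$ be the array consisting of \\
$\bullet$ the $a_{ij}$ $(i<j)$ of Proposition \ref{Alt}, if $d(m)=0$, and \\
$\bullet$ the $b_{ij}$ $(i\neq j)$ of Proposition \ref{Adj}, in Case (L). \\
It takes values in a product ${\cal Z}$ of copies of $A$ and $\F_{p}$.
The next proposition says that $Z$ is uniformly distributed, and independent of
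any data attached to the primes separately.

\begin{Proposition} \label{Independence}
For $z\in{\cal Z}$ and any measurable functions $\varphi_{i}$ with
$|\varphi_{i}|\leq 1$,
$$\EE\Big({\bf 1}_{Z=z}\prod_{i=1}^{n}\varphi_{i}(\el_{i})\Big)
=\frac{1}{\#{\cal Z}}\prod_{i=1}^{n}\EE\varphi_{i}
+O(\eta(m,\rho)^{1/2})+o(1).$$
\end{Proposition}

\noindent Proof.
We suppose that both kinds of entries are present. Otherwise one omits the
corresponding terms. Expand ${\bf 1}_{Z=z}$ in characters of ${\cal Z}$.
The trivial character gives the main term. Any other character is nontrivial on
$(a_{ij},b_{ij},b_{ji})$ for some $i<j$. After fixing all the primes except
$\el_{i}$ and $\el_{j}$, we have to bound
$\EE(\varphi(\el)\varphi'(\el')\kappa(\el,\el'))$, where
$|\varphi|,|\varphi'|\leq 1$,
$$\kappa(\el,\el')=\chi\big(c_{\el}(\el'),\,h_{\el}(\el'),\,
h_{\el}^{*}(\el')\big),$$
and $\chi$ is a nontrivial character of $A\times\F_{p}\times\F_{p}$.
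By the Cauchy--Schwarz inequality, the square of its absolute value is at most
\begin{equation} \label{Correlation}
\EE_{\el_{1},\el_{2}}\big|\EE_{\el'}\,\kappa(\el_{1},\el')
\overline{\kappa(\el_{2},\el')}\big|.
\end{equation}
The product inside is $\chi$ applied to the value at $\el'$ of
$$\xi=(c_{\el_{1}}-c_{\el_{2}},\ h_{\el_{1}}-h_{\el_{2}},\
h^{*}_{\el_{1}}-h^{*}_{\el_{2}})\in H^{1}(\Q,M\oplus\g\oplus\g(1)).$$

Put $K=\Q(\rho)$, which is unramified at $\ell_{1}$. The image $\xi(G_{K})$ is a
$G_{\Q}$-submodule. The image of inertia at $\ell_{1}$ has first component not
contained in $pM$, and its other two components are nonzero. Since $\rb$, $\g$
and $\g(1)$ are irreducible, $\xi(G_{K})$ projects onto each of the three
summands. The summands have no composition factor in common, so
$\xi(G_{K})=M\oplus\g\oplus\g(1)$.

Let $L/K$ be the extension cut out by $\xi$. It is a $D$-field, unramified
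outside $S^{+}$ and $m\ell_{1}\ell_{2}$. When $\phi_{\el'}$ runs over a coset of
$\Gal(L/K)$ above an element of $C_{\rho}$, the value $\xi(\el')$ is uniformly
distributed in $A\times\F_{p}\times\F_{p}$. If $m\ell_{1}\ell_{2}$ is good, the
inner mean in (\ref{Correlation}) is therefore $o(1)$, by
Proposition \ref{Good} (2). So (\ref{Correlation}) is at most
$\eta(m,\rho)+o(1)$, which proves the proposition.

\vspace{5mm}

Let $Y$ be a finite $A$-module, and let $\lambda_{n}(Y)$ be the probability that
a uniformly random alternating $n\times n$ matrix over $A$ has kernel isomorphic
to $Y$. The kernel and the cokernel of a square matrix over $A$ are isomorphic.
So by Theorem \ref{Model}, as $n\to\infty$ with $n\equiv r\pmod 2$,
$$\lambda_{n}(Y)\longrightarrow\mu_{r,k}(Y)
=\sum_{A^{r}\oplus G[q]\simeq Y}\mu_{r}(G).$$

\begin{Theorem} \label{Key}
Let $r\in\{0,1\}$, and let $\cN_{r}'$ be the set of $m$ with $e(m)=0$ and
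$d(m)\equiv r\pmod 2$. For such $m$ write $\cD(m)=\{\rho_{m}\}$.
In both cases,
$$\PP\big(m\in\cN_{r}',\ \Sel(m,\rho_{m})\simeq Y\big)
=\mu_{r,k}(Y)\,\PP(\cN_{r}')+o(1).$$
\end{Theorem}

\noindent Proof.
Put
$$\Phi(m,\rho)={\bf 1}_{m\in\cN_{r}'}
\big({\bf 1}_{\Sel(m,\rho)\simeq Y}-\mu_{r,k}(Y)\big).$$
By Proposition \ref{Good} (1), we must show $\int\Phi\,d\nu\to 0$.
Fix $n>d_{0}$. In view of Proposition \ref{Invariance} (2) and (\ref{Tight}),
we estimate $\EE\,\Phi(m^{(n)},\rho)$ for good $m$ with
$d(m),e(m)\leq d_{0}$.

Each $\el_{i}$ defines a linear form on $V=\Sel(m,\rb)$, namely the value at
$\el_{i}$. By Lemma \ref{Onto} and Proposition \ref{Good} (2), a given nonzero
element of $V$ is killed by this form with probability $1/p+o(1)$. So the $n$
forms fail to span the dual of $V$ with probability at most
$p^{d_{0}-n}+o(1)$.

Suppose that they span. Let $I$ be the set of $i$ for which the $i$-th form is
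not a combination of the earlier ones, and put $m_{I}=m\prod_{i\in I}\ell_{i}$.
Then $\#I=d(m)$. By Lemma \ref{OnePrime}, $d(m_{I})=0$ and
$e(m_{I})\leq 2d_{0}$.

We now fix a set $I$ of this size and the pointed primes $\el_{i}$ $(i\in I)$,
with independent forms and with $m_{I}$ good. The event that the above procedure
selects $I$ says that, for each $j\notin I$, the $j$-th form is a combination of
those with $i\in I$, $i<j$. This is a separate condition on each remaining
prime.

Apply Propositions \ref{Alt} and \ref{Adj} to the level $m_{I}$ and the
remaining $n'=n-d(m)$ primes. Then $\Sel(m^{(n)},\rho)$ is the kernel of the
alternating matrix $(a_{ij})$ of size $n'$, and $d(m^{(n)})\equiv n'\pmod 2$.
In Case (L), $e(m^{(n)})$ is determined by the $b_{ij}$ $(i\neq j)$ and by the
{\it types}
$$\big((u_{\alpha}(\el_{j}))_{\alpha},\ (v_{\beta}(\el_{j}))_{\beta},\
b(\el_{j})\big)\qquad(j\notin I).$$
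Each type depends on one prime and takes at most $p^{4d_{0}+1}$ values.
We split the expectation according to the types and the $b_{ij}$, and use
Proposition \ref{Independence} for $(m_{I},\rho)$. On each of these boundedly
many pieces, $(a_{ij})$ may be replaced by a uniformly random alternating
matrix, with an error $O(\eta(m_{I},\rho)^{1/2})+o(1)$. After this replacement,
the mean of $\Phi$ on a piece is $0$, unless $n'\equiv r\pmod 2$ and
$e(m^{(n)})=0$, in which case it is $\lambda_{n'}(Y)-\mu_{r,k}(Y)$.

By Proposition \ref{Invariance} (1) for $n+2$ primes, the errors, and the event
that $m_{I}$ is not good, contribute $o(1)$ after integration. Thus
$$\limsup_{s\to 1}\Big|\int\Phi\,d\nu\Big|\ll q^{-d_{0}}+p^{d_{0}-n}
+\sup_{n'\geq n-d_{0},\ n'\equiv r\,(2)}|\lambda_{n'}(Y)-\mu_{r,k}(Y)|,$$
with a constant independent of $n$ and $d_{0}$. Letting $n\to\infty$ and then
$d_{0}\to\infty$ completes the proof of Theorem \ref{Key}.

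\vspace{5mm}

By Lemma \ref{OnePrime} (3), $d(m)\equiv d(1)+\epsilon(m)\pmod 2$. The mean of
$(-1)^{\epsilon(m)}$ is $\prod_{\ell\in\cP}(1-\ell^{-s})/(1+\ell^{-s})=o(1)$.
Hence
\begin{equation} \label{Parity}
\PP(d(m)\equiv r\ ({\rm mod}\ 2))=\tfrac{1}{2}+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{MainA}}

Let $m$ be rigid. The $\gp$-adic Tate module of $B_{m}$ is self-dual, so the
quotient of ${\cal S}_{m}$ by its divisible part is symplectic (Flach
\cite{Fl}). The corank of ${\cal S}_{m}$ therefore has the parity of $d(m)$, and
$\cN_{r}=\cN_{r}'$.

\vspace{3mm}

\noindent (1) We take $k=1$, so that $\rho=\rb$ and $\nu$ is the restriction of
$\PP$ to the good levels. Let $m$ be good with $e=e(m)\leq d_{0}$. Write the
matrix (\ref{AdjMatrix}) as
$\left(\begin{smallmatrix}0&U\\U'&B\end{smallmatrix}\right)$.
By Lemma \ref{Onto} and Proposition \ref{Good} (2), both $U$ and $U'$ have rank
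$e$, except with probability at most $2p^{d_{0}-n}+o(1)$.
By Proposition \ref{Independence}, we may fix such $U$, $U'$ and the diagonal of
$B$, and regard the other entries of $B$ as independent and uniform.

We count the nonzero row vectors $(x,x')\in\F_{p}^{e}\times\F_{p}^{n}$ with
$x'U'=0$ and $xU+x'B=0$. There is none with $x'=0$.
There are at most $np^{e+1}$ vectors for which $x'$ has exactly one nonzero
coordinate, and each is a solution with probability at most $p^{1-n}$.
If $x'$ has at least two nonzero coordinates, then $x'B$ is uniform, so the
second equation holds with probability $p^{-n}$. At most $p^{n}$ such vectors
satisfy the first equation. So the expected number of nonzero solutions is at
most $1+np^{d_{0}+2-n}$.

A singular matrix has at least $p-1$ nonzero solutions. Hence $m^{(n)}$ is rigid
with probability at least
$$1-\frac{1+np^{d_{0}+2-n}}{p-1}-2p^{d_{0}-n},$$
up to an error whose integral is $o(1)$. Moreover
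$d(m^{(n)})\equiv d(m)+n\pmod 2$. We apply Proposition \ref{Invariance} (2) to
the indicator of $\cN_{r}$, and use (\ref{Tight}) and (\ref{Parity}).
Letting $s\to 1$, $n\to\infty$ and $d_{0}\to\infty$ in this order, we obtain
$\liminf\PP(\cN_{r})\geq\frac{1}{2}(1-\frac{1}{p-1})$.

\vspace{3mm}

\noindent (2) Choose $k$ with $p^{k-1}G=0$, and put $Y=A^{r}\oplus G$.
The cyclic factors of a symplectic group occur in pairs. It follows that
$\mu_{r,k}(Y)=\mu_{r}(G)$, and that ${\cal S}_{m}[q]\simeq Y$ if and only if
${\cal S}_{m}\simeq(\Q_{p}/\Z_{p})^{r}\oplus G$. By Lemma \ref{Local},
${\cal S}_{m}[q]=\Sel(m,\rho_{m})$. By (1) we may divide the formula of
Theorem \ref{Key} by $\PP(\cN_{r})$. This completes the proof of
Theorem \ref{MainA}.

\section{Modular symbols and an example} \label{section5}

\subsection{Proof of Theorem \ref{MainB}}

We are in Case (K). The following formula is essentially contained in \cite{Sa}
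and \cite{Kim}. We recall its derivation.

\begin{Proposition} \label{Delta}
For every $m\in\cN$, the ideal $\tilde{\delta}_{m}A$ is generated by the integer
$\#\Sel(m,E[q])$.
\end{Proposition}

\noindent Proof.
Let $H(m)$ and $H_{0}(m)$ be obtained from $\Sel(m,E[q])$ by imposing no
condition and the zero condition at $p$, respectively. As $p$ is not anomalous,
the quotient of $H^{1}(\Q_{p},E[q])$ by the Kummer image is isomorphic to $A$.
Global duality gives an exact sequence
$$H(m)\stackrel{\partial}{\longrightarrow}A\longrightarrow
\Sel(m,E[q])^{\vee}\longrightarrow H_{0}(m)^{\vee}\longrightarrow 0.$$
So the image of $\partial$ is generated by $\#\Sel(m,E[q])/\#H_{0}(m)$.

Let $\kappa_{m}\in H(m)$ be the Kolyvagin system derived from Kato's Euler
system. We use three known facts. First, $\partial(\kappa_{m})$ is a unit
multiple of $\tilde{\delta}_{m}$ (\cite{Kim} Theorem 3.11). Second, Kurihara's
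conjecture holds under our hypotheses (\cite{CS} Theorem B; see also
\cite{BCGS}), so the system is nonzero modulo $p$. Third, for a Kolyvagin system
which is nonzero modulo $p$, the class $\kappa_{m}$ generates
$\#H_{0}(m)\cdot H(m)$ for every $m$ (\cite{MR} \S 4.5).
Applying $\partial$ proves the proposition.

\vspace{5mm}

Thus $\tilde{\delta}_{m}\neq 0$ exactly when $Y=\Sel(m,E[q])$ has order less
than $q$, and then $\ord_{p}(\tilde{\delta}_{m})=\ord_{p}(\#Y)$.
For such $Y$ we have $\mu_{1,k}(Y)=0$. Also $\mu_{0,k}(Y)=\mu_{0}(Y)$ if $Y$ is
symplectic, and $\mu_{0,k}(Y)=0$ otherwise. By Theorem \ref{Key} and
(\ref{Parity}), the odd valuations have density zero, and the valuation $2j<k$
has density $\frac{1}{2}\sum_{\#G=p^{2j}}\mu_{0}(G)$. Delaunay's identity
(\cite{De1})
$$\sum_{\#G=p^{2j}}\frac{1}{\#\Sp(G)}=p^{-3j}\prod_{i=1}^{j}(1-p^{-2i})^{-1}$$
now gives Theorem \ref{MainB}.

\subsection{An example}

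Take $E=X_{0}(11)$ and $p=7$. The Galois action on $T_{7}E$ is surjective,
$\Tam(E)=5$ and $\#E(\F_{7})=10$, so both theorems apply, with $N=11$.
The set (\ref{DefP}) begins with $37$ and $73$, where $E$ has $35$ and $70$
points. In $\cN_{0}$, the group $\sha(B_{m}/\Q)[\gp^{\infty}]$ is trivial with
density about $0.8546$. It is $(\Z/7)^{2}$ with density about $0.1246$, and
$(\Z/49)^{2}$ with density about $0.0178$. For every $k$, the number
$\tilde{\delta}_{m}$ is a unit with density about $0.4273$.

\subsection{A remark on elliptic curves}

We have not proved Delaunay's original conjecture on elliptic curves.
Our method needs a family which is stable under level raising modulo $p^{k}$ for
every $k$, and the family of elliptic curves over $\Q$ is not.
Theorem \ref{MainA} concerns only the rigid levels and the prime $\gp$.
Also, Proposition \ref{Invariance} uses the multiplicativity of the weight
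$m^{-s}$, and we make no claim about natural density.

\end{document}
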